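\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\bd}{\partial}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\begin{abstract}
We show that the signatures of the Stein fillings of a fixed contact 3-manifold need not be bounded above.  In fact, the simply connected Stein fillings of the link of $x^2+y^9+z^9=0$ realise every integer as a signature.  Asymptotically, they realise every pair $(\chi,\sigma)$ between the Noether line and the Bogomolov--Miyaoka--Yau line that is allowed by the usual congruence modulo $4$.

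The main tool is transverse surgery on a knot that is the binding of open books of every genus $g \geq 2$.  It lets us place Lefschetz fibrations of unbounded genus inside Stein cobordisms with fixed ends.  The fibrations we use are holomorphic, have base $\PP^1$, and have positive signature.
\end{abstract}

\title{Transverse Surgery and the Signature of Stein Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The geography problem for a closed contact $3$-manifold asks which Euler characteristics $\chi$ and signatures $\sigma$ occur among its Stein fillings.  It is known that $\chi$ can be arbitrarily large and that $\sigma$ can be arbitrarily negative.  In this paper, we use surgery on transverse knots to settle the remaining direction, and to fill in a large region of the $(\chi,\sigma)$-plane with the fillings of one contact manifold.

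\subsection{Signatures of Stein Fillings}

Stipsicz \cite{Stipsicz} proved that $2\chi+3\sigma$ is bounded below on the Stein fillings of a given contact manifold, and conjectured that $\chi$ and $\sigma$ take only finitely many values (see also \cite{OS}).  This is true for planar contact manifolds \cite{Kaloti}, even though these can have infinitely many fillings \cite{Baykur}, and for manifolds with uniruled or Calabi--Yau caps \cite{LMY}.  Baykur and Van Horn-Morris \cite{BV1} disproved the conjecture by producing fillings with $\chi\to\infty$ and $\sigma\to-\infty$.  Further families of large fillings appear in \cite{BV2,DKP,BMV}, and for links of singularities in \cite{BNP}.

To our knowledge, it has remained open whether the signature is always bounded \emph{above}.  We show that it is not.

\begin{thm}\label{thm:unbounded}
There is a closed contact $3$-manifold, supported by a genus $2$ open book with connected binding, that has simply connected Stein fillings $X_n$ with
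$$\sigma(X_n)\to+\infty \qquad\text{and}\qquad \frac{\sigma(X_n)}{\chi(X_n)}\to\frac13.$$
\end{thm}

For slightly larger examples we can say much more.  Recall that $\chi+\sigma$ has the same residue modulo $4$ for all Stein fillings of a given contact manifold.

\begin{thm}\label{thm:geography}
Let $Y$ be one of the following:
\begin{itemize}
\item the link of $x^2+y^9+z^r=0$, for $r\geq 9$, with its canonical contact structure,
\item the circle bundle of Euler number $-1$ over a surface of genus $g\geq4$, with its Boothby--Wang contact structure,
\item any contact manifold obtained from one of these by Legendrian surgery.
\end{itemize}
For every $\varepsilon>0$ there is an $N$ with the following property.  If $\chi\geq N$ and $\sigma$ are integers such that $\chi+\sigma$ has the residue modulo $4$ determined by $Y$, and
$$\left(-\frac35+\varepsilon\right)\chi\ \leq\ \sigma\ \leq\ \left(\frac13-\varepsilon\right)\chi,$$
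then $Y$ has a simply connected Stein filling with Euler characteristic $\chi$ and signature $\sigma$.  In particular, every integer is the signature of infinitely many Stein fillings of $Y$.
\end{thm}

Taking $r=11$ gives an example that is an integral homology sphere.  In terms of $c_1^2=2\chi+3\sigma$, the two limiting lines are $c_1^2=\chi/5$ and $c_1^2=3\chi$.  These are the asymptotic boundaries of the geography of all minimal complex surfaces of general type.  We make no claim that $-3/5$ is optimal.  The constant $1/3$, however, cannot be improved for any contact manifold unless the conjectured Bogomolov--Miyaoka--Yau inequality for symplectic $4$-manifolds is false (Remark~\ref{rem:BMY}).

\subsection{Transverse Surgery on a Binding}

Let $\Sigma_g^b$ be the compact oriented surface of genus $g$ with $b$ boundary components, and let $t_\delta$ be the boundary twist of $\Sigma_g^1$.  Multiplying the monodromy of an open book by $t_\delta^m$ amounts to transverse surgery on the binding.  This is due to Baker, Etnyre, and Van Horn-Morris \cite{BEVHM} for admissible surgeries, and to Conway \cite{Conway} for inadmissible ones.

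Our starting point is the theme of \cite{Conway}: such a surgery belongs to the transverse knot, and so it can be computed in whichever presentation of the knot is convenient.  There, this is used to compare different Legendrian approximations, and to transfer tightness from model open books.  We apply it to a knot that is the binding of open books of unbounded genus.

\begin{thm}\label{thm:binding}
There are mapping classes $\phi_g\in\Mod(\Sigma_g^1)$, for $g\geq2$, such that for each $m\geq 0$, the contact manifold $Y_m$ supported by $(\Sigma_g^1,\phi_g t_\delta^m)$ does not depend on $g$.  Moreover, $\phi_2=t_at_b^{-1}$ for two non-separating curves $a$ and $b$.
\end{thm}

It follows that a positive factorisation of $t_\delta$ along non-separating curves, in \emph{any} genus $g \geq 2$, gives a Stein cobordism from $Y_1$ to $Y_2$.  The manifold in Theorem~\ref{thm:unbounded} is $Y_2$.

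\subsection{Lefschetz Fibrations of Positive Signature}

To use this, we need Lefschetz fibrations over $S^2$ with large signature and a section of square $-1$.  The first fibrations over $S^2$ with positive signature were found by Baykur and Hamada \cite{BH}.  They point out that most of their examples, and possibly all, are not holomorphic, and they do not identify a section of their basic building block.  We instead take surfaces constructed by Hirzebruch \cite{Hirzebruch}, and observe that they have projective embeddings of small degree.

\begin{thm}\label{thm:holomorphic}
For each $n\geq3$, there is a holomorphic Lefschetz fibration $Z_n\to\PP^1$ with non-separating vanishing cycles and a section of square $-1$, whose fibre genus $g_n$, number of critical points $\mu_n$, and signature are
$$g_n=1+\frac{3n^5(3n+1)}{2},\qquad \mu_n=n^5(n+1)(n+17),\qquad \sigma(Z_n)=\frac{n^5(n^2-37)}{3}.$$
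\end{thm}

The signature is positive for $n\geq7$.  We have not seen holomorphic examples with this property recorded before.

\subsection{Polarised Symplectic Manifolds}

Capping off the fillings in Theorem~\ref{thm:geography} gives the following.

\begin{cor}\label{cor:closed}
For every $\varepsilon>0$, each pair $(\chi,\sigma)$ with $\chi$ sufficiently large, $\chi+\sigma\equiv0 \pmod 4$, and $(-\frac35+\varepsilon)\chi\leq\sigma\leq(\frac13-\varepsilon)\chi$ is realised by a closed simply connected symplectic $4$-manifold $(Z,\omega)$ such that $[\omega]$ is integral, $[\omega]^2=1$, and $K_Z\cdot[\omega]=5$.
\end{cor}

By contrast, the Hodge index theorem forces $2\chi+3\sigma\leq25$ for a K\"ahler surface with such a class.

\subsection{Organisation of Paper}

Section~\ref{sec:OBD} recalls how open books give Stein cobordisms, and estimates their signatures.  Theorem~\ref{thm:binding} is proved in Section~\ref{sec:binding}.  Section~\ref{sec:holomorphic} contains the proofs of Theorem~\ref{thm:holomorphic} and Theorem~\ref{thm:unbounded}.  In Section~\ref{sec:self}, we build Stein cobordisms from a contact manifold to itself, which we use in Section~\ref{sec:geography} to prove Theorem~\ref{thm:geography} and Corollary~\ref{cor:closed}.

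\section{Open Books and Stein Cobordisms}
\label{sec:OBD}

In this section, we fix notation and collect the facts about signatures that we need.

\subsection{Background}

See \cite{Etnyre,FM,GS} for the material recalled here.

\subsubsection{Open Books}
Let $\Sigma$ be a compact connected oriented surface with non-empty boundary.  Mapping classes fix $\bd\Sigma$ pointwise and are composed from right to left, and $t_c$ is the positive Dehn twist about $c$.  An open book supports a unique contact structure up to isotopy \cite{TW,Giroux}, and we write $(\Sigma,\phi)$ also for the resulting contact manifold.  It is unchanged by conjugating $\phi$ and by positive stabilisation.

A \emph{word} is a finite sequence $w=t_{a_1}\cdots t_{a_k}$ of positive Dehn twists.  We write $|w|=k$ for its length and $[w]\in\Mod(\Sigma)$ for its product, and call $w$ \emph{allowable} if every $a_i$ is non-separating.  Attach $2$-handles along the $a_i$, placed on successive pages, with framing one less than the page framing.  Doing this to $\Sigma\times D^2$ gives a Lefschetz fibration $X(\Sigma,w)$ over the disc.  Doing it to $(\Sigma,\phi)\times[0,1]$ gives a cobordism $W(\Sigma,\phi,w)$ from $(\Sigma,\phi)$ to $(\Sigma,[w]\phi)$.

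If $w$ is allowable, then each curve can be Legendrian realised on its page, and each handle attachment is a Legendrian surgery.  By \cite{Eliashberg}, $X(\Sigma,w)$ is then a Stein filling of $(\Sigma,[w])$, and attaching $W(\Sigma,\phi,w)$ to a Stein filling of $(\Sigma,\phi)$ gives a Stein filling of $(\Sigma,[w]\phi)$.

By a \emph{surgery cobordism} we mean the trace of a (possibly empty) sequence of Legendrian surgeries.  We write $M\preceq M'$ if there is one from $M$ to $M'$.  For mapping classes, we write $\phi\leq\psi$ if $\psi\phi^{-1}$ is the product of an allowable word.  These products form a conjugation-invariant monoid.  Hence $\leq$ is transitive, it is preserved by multiplication on either side, and deleting letters from an allowable word decreases its product.  Note that $\phi\leq\psi$ implies $(\Sigma,\phi)\preceq(\Sigma,\psi)$.

\subsubsection{Chains}
If $a$ and $b$ meet once, then $t_at_b(a)=b$.  So if $a$ and $a'$ are disjoint and each meets $b$ once, then
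\begin{equation}\label{eq:swap}
t_b\,t_a\,t_{a'}\,t_b \quad\text{interchanges $a$ and $a'$.}
\end{equation}
Given a chain of curves $c_1,c_2,\ldots$, we abbreviate $t_{c_i}$ to $t_i$, and set
$$D_k=(t_1\cdots t_k)^{k+1},\qquad U_k=t_k\cdots t_2\,t_1\,t_1\,t_2\cdots t_k.$$
The braid relations imply that $D_k=D_{k-1}U_k$ and that $D_k$ commutes with $t_1,\ldots,t_k$.  Thus $U_k$ commutes with $t_1,\ldots,t_{k-1}$.  The chain relations say that
$$D_{2h}^2=t_\delta,\qquad D_{2h+1}=t_dt_e,$$
where $\delta$ bounds a neighbourhood of $c_1\cup\cdots\cup c_{2h}$, and $d\cup e$ bounds a neighbourhood of $c_1\cup\cdots\cup c_{2h+1}$.  Any non-separating curve $c$ in $\Sigma_g^1$ can be taken as $c_1$, so $t_c\leq t_\delta$.

\subsection{Signatures}

For a compact oriented $4$-manifold $X$, let $v(X)=(\chi(X),\sigma(X))$.  By Novikov additivity, $v$ is additive under gluing along closed $3$-manifolds.  Also, $\chi(W(\Sigma,\phi,w))=|w|$.  The next lemma is standard; compare Endo and Nagami \cite{EN}.

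\begin{lem}\label{lem:signature}
Let $w$ be a word whose curves lie in a connected subsurface $F\subset\Sigma$.
\begin{enumerate}
\item $|\sigma(W(\Sigma,\phi,w))-\sigma(X(F,w))|\leq b_1(F)$.
\item If $w'$ is another word in $F$, and $[w']=[w]$ in $\Mod(F)$, then
$$v(W(\Sigma,\phi,w'))-v(W(\Sigma,\phi,w))=v(X(F,w'))-v(X(F,w)).$$
\item Suppose that $F$ has $b$ boundary components, and that $[w]\in\Mod(F)$ is the $j$th power of the product of the boundary twists, where $j\geq1$.  Let $Z\to S^2$ be the Lefschetz fibration with $b$ disjoint sections of square $-j$ defined by this relation.  Then $\sigma(X(F,w))=\sigma(Z)+b-1$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $M=(\Sigma,\phi)$ and $W=W(\Sigma,\phi,w)$.  The handles are attached inside a thickening $F\times I\subset M$.  Their union $V$ with $F\times I\times[\frac12,1]$ is a copy of $X(F,w)$ in $W$.

For (1), we use rational coefficients.  The image of $H_2(M)$ lies in the radical of the intersection form of $W$, so the form descends to a subspace of $H_2(W,M)=\Q^{|w|}$.  This subspace contains $H_2(V)=\ker(\Q^{|w|}\to H_1(F))$, which has codimension at most $b_1(F)$.  Restricting a symmetric form to a hyperplane changes its signature by at most $1$, and (1) follows.

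For (2), add a collar to the outgoing boundary of $W$, so that $V$ lies in the interior.  The complement of $V$ then depends only on $\Sigma$, $\phi$, and $[w]\in\Mod(F)$.  Now use the additivity of $v$.

For (3), note that $X(F,w)$ is the complement in $Z$ of a neighbourhood of a regular fibre and the sections.  In this neighbourhood, the sections span a negative definite subspace of rank $b$, whose orthogonal complement is positive definite of rank $1$.  So the neighbourhood has signature $1-b$.
\end{proof}

We will also use the formula \cite{Matsumoto,GS} for the signature of a Lefschetz fibration $Z\to S^2$ of genus $h\in\{1,2\}$ with $\mu$ vanishing cycles, all non-separating:
\begin{equation}\label{eq:matsumoto}
\sigma(Z)=-\frac{h+1}{2h+1}\,\mu.
\end{equation}

\begin{lem}\label{lem:mod4}
Any two Stein fillings of a contact $3$-manifold have the same value of $\chi+\sigma$ modulo $4$.
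\end{lem}
\begin{proof}
Glue the same symplectic cap \cite{EH} to both.  A closed almost complex $4$-manifold has $\chi+\sigma\equiv0\pmod4$.
\end{proof}

\section{Surgery on a Binding with Many Pages}
\label{sec:binding}

In this section, we prove Theorem~\ref{thm:binding}.  We first describe a knot exterior that fibres in infinitely many ways, a phenomenon going back to Thurston \cite{Thurston}.  Admissible surgery can depend on the neighbourhood of the knot that is used (see \cite{Conway}), so we then write down contact forms for all of these fibrations that agree near the boundary.

\subsection{The Knot Exterior}

All angles take values in $S^1=\R/\Z$.  Let $Q$ be a pair of pants, with one boundary component called $\delta$, and let $P=\Sigma_1^2$.  Choose coordinates on collars of the boundary components as follows.
\begin{itemize}
\item At the two components of $\bd Q\setminus\delta$, use $(r,\varphi)$, with $r\leq0$ and $r\geq3$ respectively, oriented by $dr\wedge d\varphi$.
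\item At $\delta$, use $(u,\psi)$, with $u\leq4$, oriented by $du\wedge d\psi$.
\item At the two components of $\bd P$, use $(r,\theta)$, with $r\geq1$ and $r\leq2$ respectively, oriented by $d\theta\wedge dr$.
\end{itemize}
In each case, the boundary is where equality holds.  The degrees of $\varphi$ on its two boundary circles are opposite, so $\varphi$ extends to a map $Q\to S^1$ that is zero near $\delta$.  In the same way, $\theta$ extends to a map $P\to S^1$.  Let
$$N=(Q\times S^1_\theta)\ \cup\ ([0,1]\times T^2)\ \cup\ (P\times S^1_\varphi)\ \cup\ ([2,3]\times T^2),$$
where the two \emph{necks} have coordinates $(r,\varphi,\theta)$, and the pieces are glued by matching coordinates.  The product orientations agree with the orientation $dr\wedge d\varphi\wedge d\theta$ on the necks.  We have $\bd N=\delta\times S^1$, and $\theta$ and $\varphi$ are maps defined on all of $N$.  Fix a smooth function $\rho(r)$ on the necks that equals $1$ near $r=0,3$ and equals $0$ near $r=1,2$.

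\begin{lem}\label{lem:fibres}
For each integer $k\geq1$, the map $\pi_k=\theta+k\varphi\colon N\to S^1$ is a fibration with fibre $\Sigma_{k+1}^1$, and $\pi_k=\theta$ near $\bd N$.  The monodromy of $\pi_1$ is $t_at_b^{-1}$, where $a$ and $b$ are non-separating.
\end{lem}
\begin{proof}
The form $d\pi_k$ is positive on $\bd_\theta$ in $Q\times S^1$ and in the necks, and on $\bd_\varphi$ in $P\times S^1$.  So $\pi_k$ is a fibration.  A fibre consists of a copy of $Q$, an annulus in each neck, and a $k$-fold cyclic cover of $P$.  This cover is connected, as $\theta$ has degree $\pm1$ on each component of $\bd P$.  The fibre is therefore connected, with one boundary component and Euler characteristic $-1-2k$.

For $k=1$, consider the vector field equal to $\bd_\theta$ on $Q\times S^1$, to $\bd_\varphi$ on $P\times S^1$, and to $\rho\,\bd_\theta+(1-\rho)\,\bd_\varphi$ on the necks.  Its time-one flow is the return map.  This is the identity on the copies of $Q$ and $P$, and is $(r,\varphi)\mapsto(r,\varphi+1-\rho(r))$ on the annuli.  These are Dehn twists of opposite signs, about non-separating curves.
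\end{proof}

We define $\phi_{k+1}$ to be the monodromy of $\pi_k$, taken to be the identity on $\delta$ in the coordinate $\psi$.

\subsection{Contact Forms}

We adapt the construction of Thurston and Winkelnkemper \cite{TW}.  Choose $1$-forms $\lambda_Q$ on $Q$ and $\lambda_P$ on $P$ whose differentials are positive area forms, such that
\begin{itemize}
\item $\lambda_Q=u\,d\psi$ near $\delta$, and $\lambda_Q=r\,d\varphi$ near the rest of $\bd Q$,
\item $\lambda_P=-r\,d\theta$ near $\bd P$.
\end{itemize}
This is possible because the boundary integrals, $4+0-3$ and $2-1$, are positive.  For real $s\geq1$, let $\eta_s=d\theta+s\,d\varphi$, and let
$$\beta_s=\begin{cases}
\lambda_Q&\text{on }Q\times S^1,\\
r\rho\,d\varphi-s^{-1}r(1-\rho)\,d\theta&\text{on the necks},\\
s^{-1}\lambda_P&\text{on }P\times S^1.
\end{cases}$$
This is a smooth $1$-form on $N$.  The $3$-form $\eta_s\wedge d\beta_s$ equals $d\theta\wedge d\lambda_Q$ on $Q\times S^1$ and $d\varphi\wedge d\lambda_P$ on $P\times S^1$.  On the necks, it equals
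$$\big((r\rho)'+(r(1-\rho))'\big)\,dr\wedge d\varphi\wedge d\theta=dr\wedge d\varphi\wedge d\theta.$$
Thus $\eta_s\wedge d\beta_s>0$ everywhere.

\begin{proof}[Proof of Theorem~\ref{thm:binding}]
Fix $m\geq0$ and $k\geq1$.  Let $M_m$ be obtained from $N$ by gluing in a solid torus with coordinates $(\psi_m,R,\theta)$.  Here $\psi_m=\psi+m\theta$ is the $S^1$ coordinate, and $(R,\theta)$ are polar coordinates on the unit disc.  We extend $R$ over a collar of $\bd N$ by setting $R=5-u$.

Every $\pi_k$ extends by $\theta$ to an open book on $M_m$ whose binding is the core.  The manifold $M_m$ is $(-1/m)$-surgery on the binding in $M_0$, measured with respect to the page slope.  Since this slope is the same for all $k$, the open book $\pi_k$ on $M_m$ has monodromy $\phi_{k+1}t_\delta^m$.

Choose $C>4m$ so large that $\alpha_s=C\eta_s+\beta_s$ satisfies
$$\alpha_s\wedge d\alpha_s=C\,\eta_s\wedge d\beta_s+\beta_s\wedge d\beta_s>0$$
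on $N$ for all $s\in[1,k]$.  Near $\bd N$, we have $\alpha_s=u\,d\psi_m+(C-mu)\,d\theta$, which does not depend on $s$.  Both coefficients are positive there.  As $R$ increases, $u$ decreases and $(C-mu)/u$ increases.  We can therefore extend all the $\alpha_s$ over the solid torus by a single form $h_1(R)\,d\psi_m+h_2(R)\,d\theta$, where
\begin{itemize}
\item $(h_1,h_2)=(5-R^2,R^2)$ near $R=0$,
\item $h_1>0$, $h_1'<0$, and $(h_2/h_1)'>0$ for $R>0$.
\end{itemize}
This extension is a contact form, it is positive on the core, and its differential is a positive area form on each page.

We now have a smooth family of contact forms $\alpha_s$, for $s\in[1,k]$, on the closed manifold $M_m$.  When $s$ is an integer, $\eta_s=d\pi_s$, so $d\alpha_s$ is also positive on the pages of $\pi_s$ inside $N$.  Hence $\ker\alpha_1$ is supported by $(\Sigma_2^1,\phi_2t_\delta^m)$, and $\ker\alpha_k$ is supported by $(\Sigma_{k+1}^1,\phi_{k+1}t_\delta^m)$.  By Gray's theorem, they are isotopic.
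\end{proof}

\section{Lefschetz Fibrations of Positive Signature}
\label{sec:holomorphic}

In this section, we prove Theorem~\ref{thm:holomorphic} and deduce Theorem~\ref{thm:unbounded}.  Blowing up the base points of a pencil lowers the signature by the degree of the pencil, so we need surfaces whose signature is much larger than their degree.

\subsection{Hirzebruch's Surfaces}

The following covers and their Chern numbers are due to Hirzebruch \cite{Hirzebruch}.  We present them inside a projective bundle, which makes a small polarisation visible.

Let $\zeta=e^{\pi i/3}$, let $E=\C/\Z[\zeta]$, with origin $o$, and let $A=E\times E$.  Consider the four homomorphisms $A\to E$ given by
$$p_1=x,\qquad p_2=y,\qquad p_3=x-y,\qquad p_4=x-\zeta y.$$
Since $\zeta$ and $1-\zeta$ are units, any two of them define an isomorphism $A\to E\times E$.  Their kernels $A_i$ thus satisfy $A_i^2=0$ and $A_i\cdot A_j=1$ for $i\neq j$.  So $\Theta=A_1+A_2+A_3+A_4$ has $\Theta^2=12$.

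Fix $n\geq3$.  The $n$-torsion points of $E$ sum to zero, so they form the zero divisor of a section $s$ of $\OO_E(n^2o)$.  Let $L_i=\OO_A(nA_i)$, and let $s_i=p_i^*s\in H^0(A,L_i^n)$.  The zero set of $s_i$ consists of $n^2$ disjoint elliptic curves.  Any two of these zero sets meet transversely, and exactly in the set $A[n]$ of the $n^4$ points of order dividing $n$.

Let $\widetilde A$ be the blow-up of $A$ at $A[n]$, with exceptional divisor $\EE$, so that $\EE^2=-n^4$.  The strict transforms $B_i$ of the four zero sets are pairwise disjoint, and $B_i$ is numerically equivalent to $n^2A_i-\EE$.

For a vector bundle $V$, let $\PP(V)$ be the bundle of lines in $V$.  The $s_i$ generate the ideal of $A[n]$, so $[s_1:s_2:s_3:s_4]$ embeds $\widetilde A$ in $\PP(\bigoplus L_i^n)$.  Under this embedding, $\OO(1)$ restricts to $\OO(-\EE)$, and the $i$th coordinate hyperplane cuts out $B_i$.  Let
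$$\Phi\colon\PP\Big(\bigoplus L_i\Big)\to\PP\Big(\bigoplus L_i^n\Big)$$
be the map that raises each homogeneous coordinate to the $n$th power.  We define $S_n=\Phi^{-1}(\widetilde A)$, and let $q\colon S_n\to\widetilde A$ be the restriction of $\Phi$.

\begin{lem}\label{lem:surface}
The surface $S_n$ is smooth and connected, and $p_g(S_n)>0$.  It satisfies $\chi(S_n)=n^7$ and $\sigma(S_n)=(n^7-4n^5)/3$, and it has a very ample divisor $H$ with
$$H^2=11n^5,\qquad K_{S_n}\cdot H=9n^6-8n^5.$$
\end{lem}
\begin{proof}
Locally over $\widetilde A$, the surface $S_n$ is obtained by adjoining $n$th roots of three functions.  At most one of them vanishes at any point, and it does so to first order.  So $S_n$ is smooth, and $q$ is a cover of degree $n^3$, ramified to order $n$ over $\bigcup B_i$ and nowhere else.  The preimage of a component of $\EE$ is a complete intersection curve in a fibre $\PP^3$, and so is connected.  Every component of $S_n$ meets this curve, so $S_n$ is connected.  Pulling back a holomorphic $2$-form from $A$ shows that $p_g>0$.

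The branch curves are disjoint tori, so $\chi(S_n)=n^3\chi(\widetilde A)=n^7$.  By the ramification formula, we have the numerical equivalence
$$K_{S_n}\equiv q^*\Big(\EE+\big(1-\tfrac1n\big)\sum B_i\Big)\equiv q^*\Big(n(n-1)\,\Theta-\big(3-\tfrac4n\big)\EE\Big).$$
Hence $K_{S_n}^2=3n^7-4n^5$, and $\sigma(S_n)=(K_{S_n}^2-2\chi(S_n))/3$ is as claimed.

Each $\Theta-A_i$ is ample on $A$.  As $n\geq3$, the theorem of Lefschetz shows that the bundles $L_i'=\OO_A(n(\Theta-A_i))$ are very ample.  It follows that $\OO(1)$ is very ample on $\PP(\bigoplus (L_i')^{-1})$.  Since $(L_i')^{-1}=L_i\otimes\OO_A(-n\Theta)$, this says that $\OO(1)\otimes\OO_A(n\Theta)$ is very ample on $\PP(\bigoplus L_i)$.  Let $H$ be its restriction to $S_n$.  As $\Phi^*\OO(1)=\OO(n)$, we have
$$H\equiv q^*\big(n\,\Theta-\tfrac1n\EE\big).$$
Therefore $H^2=n^3(12n^2-n^2)=11n^5$, and
$$K_{S_n}\cdot H=n^3\big(12n^2(n-1)-(3n^3-4n^2)\big)=9n^6-8n^5.\qedhere$$
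\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holomorphic}]
Take a Lefschetz pencil in $|H|$, and let $Z_n$ be the blow-up of $S_n$ at its $11n^5$ base points.  Each exceptional curve is a section of square $-1$.  We calculate
\begin{align*}
2g_n-2&=K_{S_n}\cdot H+H^2=9n^6+3n^5,\\
\mu_n&=\chi(Z_n)+4(g_n-1)=n^7+18n^6+17n^5,\\
\sigma(Z_n)&=\sigma(S_n)-H^2=(n^7-37n^5)/3.
\end{align*}

It remains to check that the vanishing cycles are non-separating.  Let $C$ be a smooth member of the pencil.  By Lefschetz theory \cite{Lamotke}, the vanishing cycles span the kernel of the surjection $H_1(C;\Q)\to H_1(S_n;\Q)$, and their classes are conjugate, up to sign, under the monodromy.  So it is enough to show that this kernel is non-zero, that is, that $g_n>h^{1}(\OO_{S_n})$.  The adjunction sequence and Kodaira vanishing give
$$g_n-h^{1}(\OO_{S_n})=h^0(K_{S_n}+H)-p_g.$$
Since $p_g>0$, we have $h^0(K_{S_n}+H)\geq p_g+h^0(H)-1>p_g$, as required.
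\end{proof}

\subsection{Fillings of Large Signature}

We now insert these fibrations between $Y_1$ and $Y_2$.

\begin{prop}\label{prop:large}
For each $n\geq3$, the contact manifold $Y_2$ has a simply connected Stein filling $X_n$ with
$$v(X_n)=n^7\left(1,\tfrac13\right)+O(n^6).$$
\end{prop}
\begin{proof}
We first fill $Y_1$, using the genus $2$ open book.  Choose a chain $c_1,\ldots,c_4$ in $\Sigma_2^1$ with $c_1=b$.  Then
$$\phi_2t_\delta=t_a\,t_2t_3t_4\,(t_1t_2t_3t_4)^9.$$
This allowable word defines a Stein filling $X$ of $Y_1$.  It is simply connected, because the $c_i$ normally generate $\pi_1(\Sigma_2^1)$.

Now let $g=g_n$.  The fibration $Z_n$ and one of its sections of square $-1$ give an allowable word $w_n$ in $\Sigma_g^1$, with $[w_n]=t_\delta$ and $|w_n|=\mu_n$.  By Theorem~\ref{thm:binding},
$$W_n=W(\Sigma_g^1,\phi_gt_\delta,w_n)$$
is a surgery cobordism from $Y_1$ to $Y_2$.  We have $\chi(W_n)=\mu_n=n^7+O(n^6)$.  By parts (1) and (3) of Lemma~\ref{lem:signature},
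$$|\sigma(W_n)-\sigma(Z_n)|\leq2g_n=O(n^6).$$
So $X_n=X\cup W_n$ has the stated invariants.  It is simply connected, as it is obtained from $X$ by attaching $2$-handles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
Take $Y_2=(\Sigma_2^1,t_at_b^{-1}t_\delta^2)$, and apply Proposition~\ref{prop:large}.
\end{proof}

\begin{remark}\label{rem:BMY}
Suppose that some contact manifold had Stein fillings with $\chi\to\infty$ and $\sigma/\chi\geq\frac13+\varepsilon$.  Gluing on a fixed cap would give closed symplectic $4$-manifolds with $b_2^+>1$ and $3\sigma>\chi$, that is, with $c_1^2>3c_2$.  Blowing down preserves this inequality.  These would be counterexamples to the symplectic Bogomolov--Miyaoka--Yau conjecture.
\end{remark}

\section{Self-Cobordisms}
\label{sec:self}

The fillings $X_n$ give a sparse set of points in the $(\chi,\sigma)$-plane.  In this section, we build the cobordisms that fill in the gaps.  The mechanism in Lemma~\ref{lem:conjugate} is the commutator relation of Baykur, Korkmaz, and Monden \cite{BKM}, in the form used by Dalyan, Korkmaz, and Pamuk \cite{DKP} to produce arbitrarily long factorisations.

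\subsection{Model Open Books}

Let $h\in\{1,2\}$, and view $\Sigma=\Sigma_{h+1}^1$ as a neighbourhood of a chain $c_1,\ldots,c_{2h+2}$.  Let $F\cong\Sigma_h^2$ be a neighbourhood of the first $2h+1$ curves, with boundary $d\cup e$.  Write $x=c_{2h+1}$ and $y=c_{2h+2}$.  The curves $d$, $e$, and $x$ are disjoint, and each meets $y$ once.  Set
$$\Delta=t_dt_e=D_{2h+1},\qquad T=\Delta\,t_x^{-2},\qquad f_h=U_{2h+2}\,t_yt_dt_xt_y.$$
Our two models are
$$G_1=(\Sigma_2^1,f_1t_\delta^3),\qquad G_2=(\Sigma_3^1,f_2).$$

\begin{lem}\label{lem:conjugate}
For every $j \geq 0$, the mapping class $T^jf_h$ is conjugate to $f_h$.
\end{lem}
\begin{proof}
Write $U=U_{2h+2}$.  It commutes with $t_x$, so $U(x)=x$.  Since $U_{2h+1}=D_{2h}^{-1}\Delta$, and $t_y$ commutes with $D_{2h}$, we have
$$U=t_yU_{2h+1}t_y=D_{2h}^{-1}\,t_yt_dt_et_y.$$
By \eqref{eq:swap}, $U(d)=e$.  Again by \eqref{eq:swap}, $t_yt_dt_xt_y$ interchanges $d$ and $x$.  Therefore $f_h(d)=x$ and $f_h(x)=e$.  Setting $\nu=t_dt_x^{-1}$, we get $f_h\nu f_h^{-1}=t_xt_e^{-1}$, and so
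$$\nu^jf_h\nu^{-j}=(t_dt_x^{-1})^j(t_xt_e^{-1})^{-j}f_h=T^jf_h.\qedhere$$
\end{proof}

Let $\Sg_h\subset\Z^2$ be the set of values $v(W)$, where $W$ is a surgery cobordism from $G_h$ to itself.  This set contains $0$ and is closed under addition.

\begin{lem}\label{lem:slopes}
For every $j\geq1$, the set $\Sg_1$ contains a point $(10j,-6j+O(1))$, and the set $\Sg_2$ contains a point $(28j,-16j+O(1))$.
\end{lem}
\begin{proof}
In the word $D_{2h+1}$, move two of the letters $t_x$ to the right-hand end, conjugating the letters that they pass, and then delete them.  This gives a word $\tau$ of length $(2h+1)(2h+2)-2$, with $[\tau]=T$, whose curves are non-separating in $F$.  Since $t_\delta$ is central, Lemma~\ref{lem:conjugate} shows that $\tau^j$ defines a surgery cobordism $W$ from $G_h$ to itself.  Its Euler characteristic is $10j$ if $h=1$, and $28j$ if $h=2$.

The word $t_x^{2j}\tau^j$ has product $\Delta^j$ and length $(2h+1)(2h+2)j$.  By \eqref{eq:matsumoto} and Lemma~\ref{lem:signature}(3),
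$$\sigma(X(F,t_x^{2j}\tau^j))=-2(h+1)^2j+1.$$
This manifold is the union of $X(F,\tau^j)$ and $W(F,T^j,t_x^{2j})$.  The Lefschetz fibration with annulus fibre and $2j$ copies of the core as vanishing cycles is a linear plumbing of $2j-1$ spheres of square $-2$.  So Lemma~\ref{lem:signature}(1), applied to an annulus around $x$, shows that $W(F,T^j,t_x^{2j})$ has signature $-2j+O(1)$.  Using Lemma~\ref{lem:signature}(1) once more,
$$\sigma(W)=\sigma(X(F,\tau^j))+O(1)=-2h(h+2)j+O(1).\qedhere$$
\end{proof}

For the rest of this section, $\Sigma$, $F$, $\Delta$, and $T$ refer to the case $h=2$.

\begin{lem}\label{lem:absorb}
Let $w$ be a word, each of whose curves is either non-separating in $F$ or equal to $d$.  Then $[w]\leq T^{2|w|}$ in $\Mod(\Sigma)$.
\end{lem}
\begin{proof}
We have $t_d\leq\Delta$, since $e$ is non-separating in $\Sigma$, and $t_1\leq D_5=\Delta$.  The group $\Mod(F)$ commutes with $\Delta$ and acts transitively on the non-separating curves of $F$.  So every letter of $w$ is at most $\Delta$.  Next, $t_x^4\leq D_5$ gives $t_x^2\leq T$, and so $\Delta=Tt_x^2\leq T^2$.
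\end{proof}

Let $\Lambda=\{(\chi,\sigma)\in\Z^2:\chi+\sigma\equiv0 \pmod 4\}$.

\begin{lem}\label{lem:lattice}
The group generated by $\Sg_2$ contains $\Lambda$.
\end{lem}
\begin{proof}
Let $w$ be as in Lemma~\ref{lem:absorb}.  By that lemma and Lemma~\ref{lem:conjugate}, there is a surgery cobordism from $G_2$ to itself that begins with $W(\Sigma,f_2,w)$.  We may replace $w$ by any allowable word $w'$ with the same product.  If the relation $[w]=[w']$ holds in a subsurface $F'$, then Lemma~\ref{lem:signature}(2) shows that $v(X(F',w'))-v(X(F',w))$ is a difference of two elements of $\Sg_2$.  We do this for two relations (\textit{cf.\@} \cite{EN}).

First, let $F'$ be the four-holed sphere bounded by $c_1$, $c_3$, $c_5$, and $d$.  Take $w=t_1t_3t_5t_d$, and let $w'$ be the other side of the lantern relation.  The three curves of $w'$ are homologous to sums or differences of two of $c_1$, $c_3$, and $c_5$.  So they are non-separating in $\Sigma$, and they are independent in $H_1(F';\Q)$.  Thus $v(X(F',w'))=(1,0)$.  The second homology of $X(F',w)$ is generated by a sphere of square $-4$, so $v(X(F',w))=(2,-1)$.  The difference is $(-1,1)$.

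Second, let $F'\cong\Sigma_1^2$ be a neighbourhood of $c_1\cup c_2\cup c_3$.  Its boundary curves $d'$ and $e'$ each meet $c_4$ once, so they are non-separating in $F$.  Take $w=t_{d'}t_{e'}$ and $w'=D_3$.  The second homology of $X(F',w)$ is generated by a torus of square $-2$, so $v(X(F',w))=(0,-1)$.  By \eqref{eq:matsumoto} and Lemma~\ref{lem:signature}(3), $v(X(F',w'))=(10,-7)$.  The difference is $(10,-6)$.

The vectors $(-1,1)$ and $(10,-6)$ lie in $\Lambda$ and span a subgroup of index $4$ in $\Z^2$.  Hence they generate $\Lambda$.
\end{proof}

\subsection{Comparing the Models}

\begin{lem}\label{lem:chain}
If $Y$ is any of the contact manifolds in Theorem~\ref{thm:geography}, then
$$Y_2\preceq G_1\preceq G_2\preceq Y.$$
\end{lem}
\begin{proof}
In $\Mod(\Sigma_2^1)$, we have $t_a\leq t_\delta$ and $t_b^{-1}\leq1\leq f_1$.  So $\phi_2t_\delta^2\leq f_1t_\delta^3$, which gives $Y_2\preceq G_1$.

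View $\Sigma_2^1$ as a neighbourhood of $c_1\cup\cdots\cup c_4$ in $\Sigma_3^1$, and write $f_1t_\delta^3=[w]$ for an allowable word $w$ in $\Sigma_2^1$.  Stabilising twice gives $G_1=(\Sigma_3^1,[w]t_5t_6)$.  The curves of $w\,t_5$ are non-separating in $F$, and $t_6\leq f_2$.  By Lemma~\ref{lem:absorb}, $[w]t_5t_6\leq T^jf_2$ for some $j$.  So $G_1\preceq G_2$, by Lemma~\ref{lem:conjugate}.

Now extend the chain to $c_1,\ldots,c_8$ in $\Sigma_4^1$, so that $G_2=(\Sigma_4^1,f_2t_7t_8)$.  Since $D_5$ commutes with $U_6$ and $U_7$,
$$D_8=D_5U_6U_7U_8=U_6\cdot U_7\cdot t_dt_e\cdot U_8.$$
In this word, keep all of $U_6$, one letter $t_6$ from $U_7$, the letter $t_d$, and the final letters $t_5t_6t_7t_8$ of $U_8$.  What we have kept is $f_2t_7t_8$.  Thus $G_2\preceq(\Sigma_4^1,D_8)$.

The canonical contact structure on the link of $x^2+y^9+z^r=0$ is supported by the open book given by the argument of $z$ \cite{CNP}.  This open book is $(\Sigma_4^1,(t_1\cdots t_8)^r)$, and $D_8\leq(t_1\cdots t_8)^r$ for $r\geq9$.  The Boothby--Wang structure on the circle bundle of Euler number $-1$ over a surface of genus $g$ is supported by $(\Sigma_g^1,t_\delta)$.  For $g\geq4$, we have $(\Sigma_4^1,D_8)=(\Sigma_g^1,D_8t_9\cdots t_{2g})$, and
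$$D_8t_9\cdots t_{2g}\leq D_8U_9\cdots U_{2g}=D_{2g}\leq t_\delta.$$
The remaining case follows from the transitivity of $\preceq$.
\end{proof}

\section{Geography}
\label{sec:geography}

In this section, we combine the large fillings of Section~\ref{sec:holomorphic} with the cobordisms of Section~\ref{sec:self}.  We need one elementary fact.

\begin{lem}\label{lem:monoid}
Let $\Sg\subset\Z^2$ be a submonoid containing linearly independent vectors $u$ and $u'$, and let $\Gamma$ be the group that it generates.  There is a constant $c$ such that $\Sg$ contains every element of $\Gamma$ of the form $\kappa u+\kappa'u'$ with real $\kappa,\kappa'\geq c$.
\end{lem}
\begin{proof}
The group $\Gamma/(\Z u+\Z u')$ is finite.  The image of $\Sg$ is a submonoid that generates it, and hence is the whole group.  Choose a representative in $\Sg$ for each class, and let $c$ exceed all of their coordinates in the basis $u,u'$.  An element as in the statement is then one of these representatives plus a non-negative integer combination of $u$ and $u'$.
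\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geography}]
Fix surgery cobordisms from $Y_2$ to $G_1$, from $G_1$ to $G_2$, and from $G_2$ to $Y$, as provided by Lemma~\ref{lem:chain}.  Attaching these to the filling $X_n$ of Proposition~\ref{prop:large} gives a Stein filling of $Y$ with invariants
$$v_n=n^7\left(1,\tfrac13\right)+O(n^6).$$
We may also insert any surgery cobordism from $G_1$ to itself, and any from $G_2$ to itself.  Since only $2$-handles are attached to $X_n$, all of the resulting fillings are simply connected.  So, letting $\Sg=\Sg_1+\Sg_2$, every point of $v_n+\Sg$ is realised by a simply connected Stein filling of $Y$.

We may assume that $\varepsilon<1/35$, so that $s=-\frac35+\frac\varepsilon2$ lies strictly between $-\frac35$ and $-\frac47$.  By Lemma~\ref{lem:slopes}, there are vectors $u\in\Sg_1$ and $u'\in\Sg_2$, with positive first coordinates, such that $u$ has slope less than $s$ and $u'$ has slope greater than $s$.  Thus $(1,s)$ is a combination of $u$ and $u'$ with positive coefficients.

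Let $(\chi,\sigma)$ satisfy the hypotheses of the theorem.  Write
$$(\chi,\sigma)=t\left(1,\tfrac13\right)+t'(1,s),\qquad t=\frac{\sigma-s\chi}{\frac13-s},\qquad t'=\frac{\frac13\chi-\sigma}{\frac13-s}.$$
Since $0<\frac13-s<1$, we have $t\geq\varepsilon\chi/2$ and $t'\geq\varepsilon\chi$.  Also $t\leq\chi$, as $t+t'=\chi$.  Let $n=\lfloor t^{1/7}\rfloor$, which is at least $3$ when $\chi$ is large.  Then $v_n=t(1,\frac13)+O(\chi^{6/7})$, and so
$$(\chi,\sigma)-v_n=t'(1,s)+O(\chi^{6/7}).$$
Both coordinates of this vector in the basis $u,u'$ tend to infinity with $\chi$, uniformly in $\sigma$.  The vector lies in $\Lambda$, by Lemma~\ref{lem:mod4} and our hypothesis on $\chi+\sigma$.  By Lemma~\ref{lem:lattice}, it therefore lies in the group generated by $\Sg$.  Lemma~\ref{lem:monoid} now shows that it lies in $\Sg$ once $\chi$ is large enough, which proves the main statement.

For the last statement, fix $\sigma$, and let $\chi$ tend to infinity through the appropriate residue class.
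\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Let $Y=(\Sigma_4^1,t_\delta)$.  This has a concave filling $B$ that is a disc bundle over a symplectic surface $C$ of genus $4$ with $C\cdot C=1$; see \cite{Gay}.  Given a simply connected Stein filling $X$ of $Y$, let $Z=X\cup B$.  Then $v(Z)=v(X)+(-6,1)$.  The manifold $Z$ is simply connected, since $\pi_1(\bd B)\to\pi_1(B)$ is onto.

The symplectic form is exact on $X$, so its class comes from $H^2(Z,X;\R)$, which is generated by the Poincar\'e dual of $C$.  After rescaling, $[\omega]$ is dual to $C$.  Hence $[\omega]^2=1$, and the adjunction formula gives $K_Z\cdot[\omega]=2\cdot4-2-1=5$.  Finally, $v(Z)\in\Lambda$ for every $X$, so the residue class determined by $Y$ is the translate of $\Lambda$ by $(6,-1)$.  The result follows from Theorem~\ref{thm:geography}, applied with $\varepsilon/2$.
\end{proof}

\end{document}
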